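\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\mathbf e}
\newcommand{\Bl}{\mathrm{Bl}}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Projective manifolds with prescribed Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
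\maketitle

\begin{abstract}
The Hodge numbers of a smooth complex projective variety satisfy the Hodge symmetries and the Lefschetz inequalities. The construction problem asks which collections of integers with these properties actually occur. We solve it in a stable range, exactly and for the entire Hodge diamond: in every dimension, all lattice points of a translated convex cone of full dimension are realised. We also show that $h^{2,0},\dots,h^{n,0}$ are completely arbitrary when $h^{1,0}\le 2$, that the off-diagonal inner Hodge numbers of rational varieties obey no further restrictions, and that almost every admissible sequence of Betti numbers occurs. The main tool is a family of iterated blow-ups over a point. Each of them adds to the Hodge diamond a vector independent of the variety, and they can be chosen to raise a single off-diagonal primitive Hodge number by one.
\end{abstract}

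\section{Introduction}\label{intro}

Hodge numbers are among the basic invariants of a \emph{projective manifold}, by which we mean a connected smooth complex projective variety. In dimension $n$ they are non-negative integers $h^{p,q}$, $0\le p,q\le n$, with
\begin{equation}\label{eq:formal}
h^{0,0}=1,\qquad h^{p,q}=h^{q,p}=h^{n-p,n-q},\qquad h^{p,q}\ge h^{p-1,q-1}\ \text{ for } p+q\le n.
\end{equation}
Any collection with these properties is called a \emph{formal Hodge diamond}. The \emph{construction problem} asks which formal diamonds belong to projective manifolds. It is discussed in Simpson's survey~\cite{si-04}, and results in dimensions two and three can be found in~\cite{hu-89}.

Convenient coordinates on the set of formal diamonds are the \emph{primitive numbers}
\[
l^{p,q}=h^{p,q}-h^{p-1,q-1},\qquad p\ge q\ge 0,\quad p+q\le n,
\]
where entries with a negative index are zero. Apart from $l^{0,0}=1$, these are arbitrary non-negative integers. We call $l^{p,0}=h^{p,0}$ the \emph{outer} numbers, and the numbers with $q\ge1$ \emph{inner}. The outer numbers count holomorphic forms and are birational invariants. The entries with $p=q$ are called \emph{diagonal}.

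Kotschick and Schreieder~\cite{ko-sc-13} determined the linear relations and congruences among Hodge numbers. A general existence theorem was then obtained by Schreieder, at the price of giving up the middle row of the diamond.

\begin{thm}[Schreieder, {\cite[Theorem 3]{sc-15}}]\label{thm:schreieder}
Suppose that a formal diamond satisfies $l^{p,p}\ge p(n^2-2n+5)/4$ for $p<n/2$. Suppose also that $h^{k,0}=0$ for $1\le k\le n-3$, or that at most one of $h^{1,0},\dots,h^{n-1,0}$ is non-zero. Then some $n$-dimensional projective manifold has the given Hodge numbers for all $p+q\ne n$.
\end{thm}

These manifolds are cut out of larger varieties by ample hypersurfaces, which is why the middle row is not controlled. Paulsen and Schreieder~\cite{pa-sc-19} treated the whole diamond, but only modulo an integer: every formal diamond is congruent modulo $m$ to the diamond of a projective manifold. Van Dobben de Bruyn and Paulsen~\cite{do-pa-20} proved an analogue in positive characteristic. On the other hand, not every formal diamond occurs. For instance, $h^{1,1}>h^{2,0}$ on every surface, and there are further restrictions on threefolds and fourfolds with $h^{1,1}=1$, see~\cite[\S\S 1.3, 1.4]{sc-15}. This leaves the question: \emph{is there a range in which the whole diamond can be prescribed exactly?} As far as we know, it was open even whether the outer numbers of a manifold with $h^{1,0}=0$ can be prescribed.

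We use an idea from cobordism theory. Ustinovskiy and Solomadin~\cite{us-so-16}, building on work of Johnston~\cite{jo-04}, blow up a point of a manifold $X$ and then a linear subspace of the exceptional divisor. The resulting change of the Milnor number is independent of $X$. The changes therefore form a semigroup, and a coprimality argument shows that a suitable initial manifold can be brought to the required value exactly. The same two-step blow-up appears in~\cite[Lemma 6]{pa-sc-19}, where it is repeated $m$ times to cancel its effect modulo $m$. We allow longer chains of centres inside the exceptional divisor and study the semigroup of the resulting changes of the Hodge diamond. The essential point is that this semigroup contains, for all $p>q\ge1$, an element which raises $l^{p,q}$ by one and fixes all other off-diagonal primitive numbers (Lemma~\ref{lm:key}). The initial manifolds come from a separate construction with prescribed outer numbers and Betti numbers of linear growth (Lemma~\ref{lm:outer}). Our main result is the following.

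\begin{thm}\label{thm:main}
For every $n\ge 2$ there is a constant $M=M(n)$ with the following property. An $n$-dimensional formal Hodge diamond is the Hodge diamond of a projective manifold whenever
\begin{itemize}
\item[(i)] for each $p\ge 2$, either $h^{p,0}=0$ or $h^{p,0}\ge h^{1,0}-1$;
\item[(ii)] $l^{p,q}\ge M\,(h^{1,0}+\dots+h^{n,0})$ for all $p>q\ge 1$;
\item[(iii)] $l^{m,m}\ge M\,\bigl(1+\sum_{p>q\ge 0}l^{p,q}\bigr)$ for all $1\le m\le n/2$.
\end{itemize}
\end{thm}

In particular, a positive proportion of all formal diamonds is realised in each dimension (Corollary~\ref{cor:density}), and the theorem of Paulsen and Schreieder quoted above follows. We do not classify the diamonds outside this range. For several natural parts of the diamond, however, the method gives a complete or almost complete answer.

\begin{thm}\label{thm:parts}
Let $n\ge 2$.
\begin{itemize}
\item[(a)] Any non-negative integers $a_1,\dots,a_n$ with $a_1\le 2$ are the numbers $h^{1,0},\dots,h^{n,0}$ of an $n$-dimensional projective manifold.
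\item[(b)] If at most one of the numbers $h^{1,0},\dots,h^{n,0}$ of a formal diamond is non-zero, then some projective manifold has the given $h^{p,q}$ for all $p\ne q$. If all of them vanish, the manifold can be chosen rational.
\item[(c)] Let $b_0,\dots,b_{2n}$ be the row sums of a formal diamond. If $b_{2m}-b_{2m-2}\ge M(n)$ for $1\le m\le n/2$, then $b_0,\dots,b_{2n}$ are the Betti numbers of a projective manifold.
\end{itemize}
\end{thm}

Part (c) should be compared with~\cite[Corollary 4]{sc-15}, where $b_n$ is not controlled. We also prescribe the inner Hodge numbers within an arbitrary birational class (Theorem~\ref{thm:blowups} and Corollary~\ref{cor:iff}).

\section{Modifications of projective manifolds and their Hodge numbers}

\subsection{Hodge polynomials}

We write $H(X)=\sum h^{p,q}(X)u^pv^q$ and $w=uv$. For two polynomials, $P\equiv Q$ means that $P-Q\in\Z[w]$. A projective manifold is \emph{diagonal} if $H(X)\equiv0$. The following extension of $H$ to arbitrary varieties will let us compute by cutting into pieces.

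\begin{thm}[Deligne, see {\cite[\S 1]{da-kh-87}}]\label{thm:E}
For a complex algebraic variety $V$, possibly reducible, put
\[
E(V)=\sum_{j,p,q}(-1)^j\,h^{p,q}\bigl(H^j_c(V)\bigr)\,u^pv^q .
\]
Then $E$ is additive for finite partitions into locally closed subsets and multiplicative for Zariski locally trivial fibrations. For a projective manifold, $E(V)(u,v)=H(V)(-u,-v)$.
\end{thm}

Throughout the paper $\Lambda=\P^1\setminus\{0,1,\infty\}$. We have $E(\C^*)=w-1$ and $E(\Lambda)=w-2$. Hence a projective manifold partitioned into pieces of the form $\Lambda^i\times(\C^*)^j$ is diagonal. This applies in particular to toric manifolds.

Fix $n\ge2$ and put
\[
I_n=\{(p,q)\mid p\ge q\ge 1,\ p+q\le n\}.
\]
The inner primitive numbers of an $n$-dimensional manifold $X$ form a vector $l(X)\in\Z^{I_n}$. Its $(p,q)$-entry is the coefficient of $u^pv^q$ in $(1-w)H(X)$. We use the notation $l(h)$ for the corresponding vector of a formal diamond $h$. The standard basis of $\Z^{I_n}$ is denoted by $\e_{p,q}$, and a vector is \emph{diagonal} if it is a combination of the $\e_{m,m}$.

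\subsection{Blow-ups of submanifolds}

\begin{pr}[see {\cite[Theorem 7.31]{vo-02}}]\label{pr:blowup}
Let $Z$ be a connected closed submanifold of codimension $c\ge2$ in a projective manifold $X$. Then
\[
H(\Bl_ZX)=H(X)+(w+\dots+w^{c-1})\,H(Z).
\]
\end{pr}

For a projective manifold $Z$ of dimension $k\le n-2$, put $c=n-k$ and define $\beta(Z)\in\Z^{I_n}$ by
\begin{equation}\label{eq:beta}
\beta^{p,q}(Z)=h^{p-1,q-1}(Z)-h^{p-c,q-c}(Z).
\end{equation}

\begin{lm}\label{lm:beta}
\begin{itemize}
\item[(1)] If $\dim X=n$, blowing up $Z\subset X$ preserves the outer numbers and adds $\beta(Z)$ to $l(X)$.
\item[(2)] All entries of $\beta(Z)$ are non-negative. If $Z$ is diagonal, so is $\beta(Z)$.
\item[(3)] A number $h^{a,b}(Z)$ with $a\ge b$ and $a+b=k$ enters $\beta(Z)$ only through the term $h^{a,b}(Z)\,\e_{a+1,b+1}$.
\end{itemize}
\end{lm}
\begin{proof}
By Proposition~\ref{pr:blowup}, the polynomial $(1-w)H$ changes by $(w-w^c)H(Z)$. This gives (1).

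The two numbers in~\eqref{eq:beta} lie in the same column of the diamond of $Z$. Their degrees $j_1=p+q-2$ and $j_2=p+q-2c$ satisfy $j_2<j_1<2k-j_2$. So the first number is at least the second, by~\eqref{eq:formal} for $Z$. The second claim of (2) is clear.

For (3), note that $(a+c,b+c)\notin I_n$, because $a+b+2c>n$.
\end{proof}

We recall a standard way to remove the indeterminacy of a rational function.

\begin{lm}\label{lm:separate}
Let $D$ be a simple normal crossing divisor on a projective manifold $W$, and let $\phi\neq0$ be a rational function whose zeros and poles lie in $D$. Then $\phi$ becomes a morphism to $\P^1$ after finitely many blow-ups, each centred at an irreducible component of the intersection of two components of $D$. Here $D$ is replaced by its reduced preimage after every step.
\end{lm}
\begin{proof}
Let $m_i$ be the order of $\phi$ along the component $D_i$. Call a component of $D_i\cap D_j$ \emph{bad}, of height $m_i-m_j$, if $m_i>0>m_j$. If there are no bad components, $\phi$ is a morphism.

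Otherwise, blow up a bad component of $D_i\cap D_j$ of maximal height $\mu$. The order of $\phi$ along the exceptional divisor is $m=m_i+m_j$, so $m_j<m<m_i$. A new bad component lies on the exceptional divisor and on the strict transform of some $D_l$ which meets the centre. If $m>0>m_l$, its height is $m-m_l<m_i-m_l\le\mu$. If $m_l>0>m$, its height is $m_l-m<m_l-m_j\le\mu$. Thus the number of bad components of height $\mu$ drops and no higher ones appear. The process therefore terminates.
\end{proof}

\subsection{Modifications along chains}

\begin{definition}\label{def:chain}
Let $1\le m\le n-1$. A \emph{chain} in $\P^m$ is a finite sequence $\mc Z=(Z_0,\dots,Z_r)$, possibly empty, of connected closed submanifolds $Z_i\subsetneq W_i$, where $W_0=\P^m$ and $W_{i+1}=\Bl_{Z_i}W_i$.

For an $n$-dimensional projective manifold $X$, the \emph{modification} $B_{\mc Z}(X)\to X$ is obtained as follows. Blow up a point of $X$ and identify $W_0$ with a linear subspace of the exceptional divisor $\P^{n-1}$. Blow up the ambient manifold along $Z_0$. The strict transform of $W_0$ is then $W_1$, so we can blow up the ambient manifold along $Z_1$, and so on up to $Z_r$.
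\end{definition}

All centres have dimension at most $n-2$, and $B_{\mc Z}(X)$ is again a projective manifold. Lemma~\ref{lm:beta} gives the following.

\begin{pr}\label{pr:universal}
The manifolds $X$ and $B_{\mc Z}(X)$ have the same outer numbers, and the difference
\[
s(\mc Z):=l(B_{\mc Z}(X))-l(X)=\beta(\mathrm{pt})+\beta(Z_0)+\dots+\beta(Z_r)
\]
depends only on $n$ and $\mc Z$.
\end{pr}

Let $S_n\subset\Z^{I_n}$ be the semigroup with zero generated by all the vectors $s(\mc Z)$. By Proposition~\ref{pr:universal}, any element of $S_n$ can be added to $l(X)$, for any $X$, by a sequence of blow-ups.

\begin{ex}\label{ex:Bk}
The empty chain gives the vector $s_{1,1}:=\e_{1,1}$. A chain consisting of one linear subspace $\P^k$ gives the modification $B_k$ of~\cite{us-so-16}. For $k=m-1$ with $2\le m\le n/2$ we have $c=n-m+1>n/2$, so the second term of~\eqref{eq:beta} vanishes. Hence $S_n$ contains
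\[
s_{m,m}:=2\e_{1,1}+\e_{2,2}+\dots+\e_{m,m}.
\]
\end{ex}

\section{Construction of manifolds with prescribed Hodge numbers}

\subsection{Proof of the main theorem}

The proof rests on two lemmata. The first supplies enough elements of $S_n$.

\begin{lm}\label{lm:key}
Let $(p,q)\in I_n$.
\begin{itemize}
\item[(a)] If $p>q$, then $S_n$ contains a vector $s_{p,q}$ such that $s_{p,q}-\e_{p,q}$ is diagonal.
\item[(b)] If $p-q\le 1$ and $(p,q)\ne(1,1)$, then there are a diagonal vector $r_{p,q}$ and an integer $1\le\lambda_{p,q}\le n$ such that
\[
r_{p,q}+d\,\lambda_{p,q}\,\e_{p,q}\in S_n\qquad\text{for all } d\ge1.
\]
\end{itemize}
\end{lm}

The second supplies the initial manifolds. We write $b(X)$ for the sum of all Betti numbers.

\begin{lm}\label{lm:outer}
There is a constant $M_0=M_0(n)\ge1$ with the following property. Let $a_1,\dots,a_n$ be non-negative integers such that, for each $p\ge2$, either $a_p=0$ or $a_p\ge a_1-1$. Then there is an $n$-dimensional projective manifold $X$ with
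\[
h^{p,0}(X)=a_p\quad(1\le p\le n),\qquad b(X)\le M_0\,(1+a_1+\dots+a_n).
\]
\end{lm}

Lemma~\ref{lm:key} is proved in Sections~\ref{sec:hyper} and~\ref{sec:quadric}, and Lemma~\ref{lm:outer} in Section~\ref{sec:outer}. Assuming them for now, we first treat a fixed birational class.

\begin{thm}\label{thm:blowups}
There is a constant $M_1=M_1(n)$ with the following property. Let $X$ be an $n$-dimensional projective manifold, let $h$ be a formal diamond with the same outer numbers, and put $\delta=l(h)-l(X)$. Suppose that
\[
\delta^{p,q}\ge 0\quad (p>q\ge1),\qquad
\delta^{m,m}\ge M_1\Bigl(1+\sum_{p-q\ge2}\delta^{p,q}\Bigr)\quad(1\le m\le n/2).
\]
Then $h$ is the Hodge diamond of a manifold obtained from $X$ by blow-ups with smooth centres.
\end{thm}
\begin{proof}
It is enough to show that $\delta\in S_n$. Let $A$ bound the absolute values of the entries of the finitely many vectors $s_{p,q}$ and $r_{p,q}$ from Example~\ref{ex:Bk} and Lemma~\ref{lm:key}. Put $M_1=An^3+1$ and $\Sigma=\sum_{p-q\ge2}\delta^{p,q}$. We subtract vectors from $\delta$ in three steps.

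\emph{Step 1.} For each $(p,q)$ with $p-q\ge2$, subtract $\delta^{p,q}s_{p,q}$.

\emph{Step 2.} For each $(p,q)$ with $p-q=1$, write $\delta^{p,q}=d\lambda_{p,q}+\rho$ with $0\le\rho<\lambda_{p,q}$. Subtract $\rho\, s_{p,q}$ and, if $d\ge1$, also $r_{p,q}+d\lambda_{p,q}\e_{p,q}$.

So far we have subtracted an element of $S_n$, and the remainder is diagonal.

\emph{Step 3.} Subtract $r_{m,m}$ for every $2\le m\le n/2$. Then, for $m=\lfloor n/2\rfloor,\dots,2$ in this order, subtract fewer than $\lambda_{m,m}$ copies of $s_{m,m}$ so that the $(m,m)$-entry becomes divisible by $\lambda_{m,m}$. By Example~\ref{ex:Bk} this is possible and does not affect the entries already treated.

Call the result $\delta'$. Each index with $p-q\le1$ has used at most $n$ of the vectors $s_{p,q}$, $r_{p,q}$, and $|I_n|\le n^2$. So at most $\Sigma+n^3$ such vectors were subtracted in total, and
\[
\delta'^{\,m,m}\ge M_1(1+\Sigma)-A(\Sigma+n^3)\ge1 \qquad(1\le m\le n/2).
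\]
For $m\ge2$ we therefore have $\delta'^{\,m,m}=d_m\lambda_{m,m}$ with $d_m\ge1$. Consequently
\[
\delta'+\sum_{m\ge2}r_{m,m}=\delta'^{\,1,1}s_{1,1}+\sum_{m\ge2}\bigl(r_{m,m}+d_m\lambda_{m,m}\e_{m,m}\bigr)\in S_n .
\]
The left-hand side is $\delta$ minus an element of $S_n$. Hence $\delta\in S_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $M=M_1+2M_0$, and let $h$ satisfy (i)--(iii). Write $a=h^{1,0}+\dots+h^{n,0}$. If $a=0$, take $X=\P^n$. Otherwise take the manifold $X$ of Lemma~\ref{lm:outer} with $a_p=h^{p,0}$, which exists by (i). In both cases $X$ has the outer numbers of $h$, and all entries of $l(X)$ lie between $0$ and $2M_0a$.

Let $\delta=l(h)-l(X)$. By (ii), we have $0\le\delta^{p,q}\le l^{p,q}(h)$ for $p>q\ge1$. By (iii),
\[
\delta^{m,m}\ge M\Bigl(1+a+\sum_{p>q\ge1}l^{p,q}(h)\Bigr)-2M_0a\ge M_1\Bigl(1+\sum_{p-q\ge2}\delta^{p,q}\Bigr).
\]
Thus Theorem~\ref{thm:blowups} applies.
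\end{proof}

\subsection{Hypersurfaces with one off-diagonal Hodge number}\label{sec:hyper}

For Lemma~\ref{lm:key}(a) we need a centre with a single pair of non-zero off-diagonal Hodge numbers. Manifolds of this kind were found by Schreieder~\cite[\S 8]{sc-15}, extending a construction of Cynk and Hulek~\cite{cy-hu-07}. They are resolved quotients of powers of a hyperelliptic curve, and the manifold $Z$ below is birational to such a quotient. The additional difficulty here is to embed the centre. We must reach it by a chain whose earlier members create no off-diagonal classes.

\begin{pr}\label{pr:hyper}
Let $a>b\ge0$, $k=a+b$ and $g\ge1$. There is a manifold $W$, obtained from $\P^{k+1}$ by blow-ups with connected smooth diagonal centres, and a connected smooth hypersurface $Z\subset W$ such that
\[
H(Z)\equiv g\,(u^av^b+u^bv^a).
\]
\end{pr}

Let $y,x_1,\dots,x_k$ be the standard coordinates on the torus of $\P^{k+1}$. Put $N=2g+1$ and $f(x)=x(x-1)$. Let $\varepsilon_i=1$ for $i\le a$ and $\varepsilon_i=-1$ for $i>a$. Consider
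\[
\phi=y^{-N}\prod_{i=1}^k f(x_i)^{\varepsilon_i},\qquad Z^\circ=\{\phi=1\}\subset\C^*\times\Lambda^k .
\]
The variety $Z^\circ$ is irreducible, because the product $\prod f(x_i)^{\varepsilon_i}$ has a simple zero along $x_1=0$. The hypersurface $Z$ will be its closure.

\begin{lm}\label{lm:open}
$E(Z^\circ)=(w-2)^k+(-1)^kg\,(u^av^b+u^bv^a)$.
\end{lm}
\begin{proof}
Let $C^\circ=\{z^N=f(x),\ x\in\Lambda\}$, with the group $\mu_N$ of roots of unity acting on $z$. Its smooth completion $C$ is the hyperelliptic curve $(2x-1)^2=4z^N+1$ of genus $g$. Since $N$ is odd, $C\setminus C^\circ$ consists of three points, each fixed by $\mu_N$.

For $j\in\Z/N$, let the subscript $j$ denote the eigenspace on which $\zeta\in\mu_N$ acts by $\zeta^j$. Then $H^*_c(C^\circ)_0=H^*_c(\Lambda)$, and $H^*_c(C^\circ)_j=H^1(C)_j$ for $j\neq0$. The forms $z^{j-1}dz/(2x-1)$, $1\le j\le g$, are a basis of $H^{1,0}(C)$. Hence, for $1\le j\le g$, the space $H^1(C)_j$ is a line of type $(1,0)$ and $H^1(C)_{-j}$ is a line of type $(0,1)$.

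The formula $y=\prod z_i^{\varepsilon_i}$ identifies $Z^\circ$ with $(C^\circ)^k/K$, where $K=\{(\zeta_i)\in\mu_N^k\mid\prod\zeta_i^{\varepsilon_i}=1\}$. The characters of $\mu_N^k$ trivial on $K$ are $(j\varepsilon_1,\dots,j\varepsilon_k)$, $j\in\Z/N$. Therefore
\[
H^*_c(Z^\circ)=H_c^*(\Lambda^k)\oplus\bigoplus_{j\ne0}\ \bigotimes_{i=1}^kH^1(C)_{j\varepsilon_i}.
\]
For $1\le j\le g$, the summands indexed by $j$ and $-j$ are lines in degree $k$, of types $(a,b)$ and $(b,a)$ respectively.
\end{proof}

We now construct $W$. First apply Lemma~\ref{lm:separate} successively to $x_1,\dots,x_k$, starting from $\P^{k+1}$ with its coordinate hyperplanes. All centres are toric, hence diagonal. The result is a toric manifold $W'$ with a toric morphism
\[
x=(x_1,\dots,x_k)\colon W'\to(\P^1)^k.
\]
Let $D\subset W'$ be the complement of $\C^*\times\Lambda^k$. It consists of the toric boundary and the divisors $\{x_i=1\}$, and it contains the zeros and poles of $\phi$. We are going to apply Lemma~\ref{lm:separate} to $\phi$ and $D$. To follow this process we use toric charts; for the facts on toric varieties see~\cite{fu-93}.

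Consider a partition $\{1,\dots,k\}=I\sqcup J$ and a point $\xi\in\{0,1,\infty\}^J$. The subsets $\Lambda^I\times\{\xi\}$ form a partition of $(\P^1)^k$, and each has the Zariski open neighbourhood
\[
U_{I,\xi}=\Lambda^I\times\prod_{j\in J}\bigl(\Lambda\cup\{\xi_j\}\bigr).
\]
For $j\in J$, put $t_j=x_j$, $x_j-1$ or $1/x_j$, according as $\xi_j=0$, $1$ or $\infty$. These coordinates identify $U_{I,\xi}$ with an open neighbourhood of $\Lambda^I\times\{0\}$ in $\Lambda^I\times\A^J$.

\begin{lm}\label{lm:charts}
The divisor $D\subset W'$ has simple normal crossings. Let $\widetilde W$ be obtained from $W'$ by any sequence of blow-ups of the kind allowed in Lemma~\ref{lm:separate}. Then for every $(I,\xi)$ there is a smooth toric variety $T$, with torus coordinates $y$ and $(t_j)_{j\in J}$, such that:
\begin{itemize}
\item[(1)] the functions $t_j$ define a proper morphism $T\to\A^J$;
\item[(2)] the parts of $\widetilde W$ and of $\Lambda^I\times T$ lying over $U_{I,\xi}$ are isomorphic, compatibly with the coordinates;
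\item[(3)] under this isomorphism $D$ corresponds to $\Lambda^I\times\partial T$, where $\partial T$ is the toric boundary.
\end{itemize}
Moreover, all centres of these blow-ups are diagonal.
\end{lm}
\begin{proof}
We begin with $\widetilde W=W'$. Let $J_1=\{j\in J\mid\xi_j=1\}$. Consider the torus-invariant open subset of $W'$ on which $x_i\in\C^*$ for $i\in I\cup J_1$ and $t_j\neq\infty$ for $j\in J\setminus J_1$. Its cones are annihilated by the characters $x_i$, $i\in I\cup J_1$, which are part of a basis of the character lattice. So it splits as $(\C^*)^{I\cup J_1}\times T_0$, where $T_0$ is smooth, toric and proper over $\A^{J\setminus J_1}$. Then $T=\A^{J_1}\times T_0$ satisfies (1)--(3). The charts are Zariski open and cover $W'$, so $D$ has simple normal crossings.

Suppose that (1)--(3) hold at some stage. Two toric divisors of $T$ are either disjoint or meet in a single orbit closure of codimension two. So over $U_{I,\xi}$ the next centre is either empty or the product of $\Lambda^I$ with such an orbit closure. Replacing $T$ by the corresponding toric blow-up preserves (1)--(3).

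Finally, the fibre of $T$ over $0\in\A^J$ is a union of orbits. Hence at every stage the manifold is partitioned into pieces
\begin{equation}\label{eq:pieces}
\Lambda^I\times O,\qquad O\subset T\ \text{ a torus orbit lying over } 0\in\A^J,
\end{equation}
where $(I,\xi)$ runs over all possibilities. The next centre is a union of such pieces, and so it is diagonal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:hyper}]
Let $W\to W'$ be the result of applying Lemma~\ref{lm:separate} to $\phi$. Put $Z=\phi^{-1}(1)$, the fibre of the morphism $\phi\colon W\to\P^1$.

Let $\C^*$ act on $W'$ by rescaling $y$. This action preserves $D$ and, since $\C^*$ is connected, every centre. So it lifts to $W$, and $\phi(\tau\cdot z)=\tau^{-N}\phi(z)$ for $\tau\in\C^*$. All fibres of $\phi$ over $\C^*$ are thus isomorphic, and $Z$ is a smooth hypersurface by generic smoothness. The same formula shows that $Z$ contains no component of $D$. Hence $Z^\circ$ is dense in $Z$, and $Z$ is connected.

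We intersect $Z$ with the pieces~\eqref{eq:pieces}. If $J=\varnothing$, then $T=\P^1$ with coordinate $y$, and the three pieces together contribute exactly $Z^\circ$.

Let $J\ne\varnothing$. The function $f$ has simple zeros at $0$ and $1$ and a double pole at $\infty$. So in the chart $(I,\xi)$ we have
\[
\phi=\mu\cdot\eta(t)\cdot\prod_{i\in I}f(x_i)^{\varepsilon_i},\qquad
\mu=y^{-N}\prod_{j\in J}t_j^{m_j},\qquad m_j\in\{\pm1,\pm2\},
\]
where $\eta$ is regular and invertible, with $\eta(0)=\pm1$. Let $\sigma$ be the cone of the orbit $O$. Since $\phi$ is a morphism, the exponent vector of the monomial $\mu$ is either non-negative on $\sigma$ or non-positive on $\sigma$.

If this vector is not orthogonal to $\sigma$, then $\mu$ is identically $0$ or $\infty$ on $O$, and $Z$ misses the piece. Otherwise $\mu$ is a character of the torus $O$. Its exponent vector is primitive, because $\gcd(N,m_j)=1$, and so it is also primitive in the character lattice of $O$. Thus $\mu$ can be taken as one of the coordinates on $O$. The equation $\phi=1$ expresses this coordinate as an invertible function on $\Lambda^I$, and therefore
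\[
Z\cap(\Lambda^I\times O)\simeq\Lambda^I\times(\C^*)^{\dim O-1}.
\]
We conclude that $E(Z)\equiv E(Z^\circ)$. The proposition now follows from Lemma~\ref{lm:open} and Theorem~\ref{thm:E}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:key}(a)]
Apply Proposition~\ref{pr:hyper} with $(a,b)=(p-1,q-1)$ and $g=1$. Here $k+1=p+q-1\le n-1$. So the centres of $W\to\P^{k+1}$, followed by $Z$, form a chain $\mc Z$. By Lemma~\ref{lm:beta}, the point and the centres preceding $Z$ contribute diagonal vectors to $s(\mc Z)$, while $\beta(Z)-\e_{p,q}$ is diagonal.
\end{proof}

\subsection{Hodge numbers of quadric bundles}\label{sec:quadric}

For Lemma~\ref{lm:key}(b) we need a family of centres, in a fixed ambient manifold, in which only one Hodge number grows.

Let $k\ge1$, and let $(t_0:t_1:z_1:\dots:z_k)$ be coordinates on $\P^{k+1}$. The blow-up $Y$ of $\P^{k+1}$ along $\Pi=\{t_0=t_1=0\}\simeq\P^{k-1}$ lies in $\P^{k+1}\times\P^1$ and is a $\P^k$-bundle over $\P^1$. For $d\ge1$, choose binary forms $F_0,\dots,F_k$ in $t_0,t_1$ whose product has no multiple roots, with $\deg F_0=d+2$ and $\deg F_i=d$ for $i\ge1$. Let $Q_d\subset Y$ be the strict transform of the hypersurface
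\[
F_0+F_1z_1^2+\dots+F_kz_k^2=0 .
\]

\begin{pr}\label{pr:quadric}
The variety $Q_d$ is a projective manifold of dimension $k$, and its Betti numbers other than $b_k$ do not depend on $d$. If $k$ is even, then $Q_d$ is diagonal and $b_k(Q_d)=(k+1)d+4$. If $k$ is odd, then
\[
H(Q_d)\equiv\tfrac12(k+1)\,d\;w^{(k-1)/2}(u+v).
\]
\end{pr}
\begin{proof}
Over the chart of $\P^1$ with coordinate $\tau=t_0/t_1$, we have $Y=\A^1\times\P^k$, and $Q_d$ is given by
\[
\sum_{i=0}^kF_i(\tau,1)\,z_i^2=0 .
\]
The other chart is similar. There are $\nu=(k+1)d+2$ singular fibres, all of corank one. At the singular point of such a fibre, the derivative of the equation in $\tau$ is non-zero, since the roots are simple. Hence $Q_d$ is smooth.

The divisor $Q_d$ belongs to the restriction of $\mc O(2,d)$, so it is ample. By the Lefschetz hyperplane theorem, $Q_d$ is connected and $b_j(Q_d)=b_j(Y)$ for $j<k$. The odd Betti numbers of $Y$ vanish, and its even ones are $1,2,\dots,2,1$. By Poincar\'e duality, the Betti numbers of $Q_d$ in degrees $j\ne k$ are independent of $d$ and vanish for odd $j$. They add up to $2k-2$ for even $k$ and to $2k$ for odd $k$.

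A smooth quadric in $\P^k$ has Euler characteristic $k$ for even $k$ and $k+1$ for odd $k$. For a quadric of corank one the two values are exchanged. So the Euler characteristic of $Q_d$ is $2k+\nu$ for even $k$ and $2k+2-\nu$ for odd $k$. This gives
\[
b_k(Q_d)=\nu+2\quad(k\text{ even}),\qquad b_k(Q_d)=\nu-2\quad(k\text{ odd}).
\]

It remains to find the Hodge types. By Tsen's theorem, every quadratic form in at least three variables over $\C(\tau)$ is isotropic. So over a dense open subset $U\subset\P^1$, our form is a sum of $\lfloor k/2\rfloor$ hyperbolic planes and a non-degenerate form of rank one ($k$ even) or two ($k$ odd).

A quadric $\{xy+q'=0\}$ is the disjoint union of an affine space $\{x\ne0\}$, a point, and a line bundle over the quadric $\{q'=0\}$. Applying this repeatedly over $U$, we get
\[
E(Q_d|_U)\equiv w^{\lfloor k/2\rfloor}E(R),
\]
where $R$ is empty for even $k$ and is an \'etale double cover of $U$ for odd $k$. In the latter case $R$ is a smooth curve, so $E(R)\in\Z[w]+\Z(u+v)$. The finitely many remaining fibres are complex quadrics, which have $E\equiv0$ by the same decomposition. Thus $Q_d$ is diagonal for even $k$, and $H(Q_d)$ is congruent to a multiple of $w^{(k-1)/2}(u+v)$ for odd $k$. The multiple is $b_k(Q_d)/2$.
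\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:key}(b)]
Put $k=p+q-2$, so that $1\le k\le n-2$, and consider the chain $(\Pi,Q_d)$ in $\P^{k+1}$. Let $\lambda_{p,q}=k+1$ if $p=q$, and $\lambda_{p,q}=(k+1)/2$ if $p=q+1$. By Proposition~\ref{pr:quadric} and Lemma~\ref{lm:beta}, the vector $s(\Pi,Q_d)-d\lambda_{p,q}\e_{p,q}$ is diagonal and independent of $d$.
\end{proof}

\begin{ex}
For $n=3$ and $k=1$, the centre $\Pi$ is a point and $Q_d$ is a curve of genus $d$. Then $s(\Pi,Q_d)=3\e_{1,1}+d\,\e_{2,1}$, so Theorem~\ref{thm:blowups} holds with $M_1(3)=3$.
\end{ex}

\subsection{Manifolds with prescribed outer numbers}\label{sec:outer}

We prove Lemma~\ref{lm:outer} by constructing an isotrivial fibration over a curve. Its fibre depends only on the set
\[
P=\{p\mid 2\le p\le n,\ a_p>0\},
\]
and each number $a_p$ is governed by the number of singular fibres of one type. As in~\cite{cy-hu-07,sc-15}, we read off the cohomology of a quotient from characters. The point is to choose the characters so that different degrees do not interact.

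Let $G=\{\pm1\}^P$, with standard generators $\gamma_p$ and coordinate characters $\chi_p$.

\begin{lm}\label{lm:fibre}
There is an $(n-1)$-dimensional projective manifold $F$ with a faithful action of $G$ such that
\[
H^*(F,\mc O)=\C\cdot1\oplus\bigoplus_{p\in P}\C\cdot\theta_p ,
\]
where $\theta_p$ has degree $p-1$ and transforms by the character $\chi_p$.
\end{lm}
\begin{proof}
Let $L$ be the smooth projective curve obtained from $\P^1$ by adjoining the square roots of
\[
x(x-1)(x-2)\qquad\text{and}\qquad x(x-1)(x-3).
\]
Its Galois group $\Gamma\simeq(\Z/2)^2$ acts on these roots by characters $\alpha$ and $\alpha'$. The double covers of $\P^1$ corresponding to $\alpha$, $\alpha'$ and $\alpha\alpha'$ have genera $1$, $1$ and $0$. Hence $H^0(L,\mc O)$ is the trivial character and $H^1(L,\mc O)=\alpha\oplus\alpha'$. The character $\alpha\alpha'$ does not occur in $H^*(L,\mc O)$.

For $p\in P$, define a character of $\Gamma^{n-1}$ by
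\[
\psi_p=(\underbrace{\alpha',\dots,\alpha'}_{p-2},\ \alpha,\ 1,\dots,1).
\]
For $S\subset P$, put $\psi_S=\prod_{p\in S}\psi_p$. If $S\neq\varnothing$, then $\psi_S$ has the entry $\alpha$ in position $\max S-1$, so it is non-trivial. Therefore $(\psi_p)_{p\in P}\colon\Gamma^{n-1}\to G$ is surjective. Let $K$ be its kernel. The group $G$ acts on $V=L^{n-1}/K$, and
\[
H^*(V,\mc O)=\bigoplus_{S\subset P}H^*(L^{n-1},\mc O)_{\psi_S}.
\]

We evaluate the summands by the K\"unneth formula. For $S=\varnothing$ we get the constants. For $S=\{p\}$ we get a line in degree $p-1$. If $|S|\ge2$, let $p'$ be the second largest element of $S$. Then $\psi_S$ has the entry $\alpha\alpha'$ in position $p'-1$, and the summand is zero.

Let $F\to V$ be a $G$-equivariant projective resolution~\cite[\S 3.9]{ko-07}. Quotient singularities are rational~\cite[Proposition 5.15]{ko-mo-98}, so $H^*(F,\mc O)=H^*(V,\mc O)$ as representations of $G$. The action is faithful because every $\chi_p$ occurs.
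\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:outer}]
Fix one manifold $F$ as above for each of the finitely many possible sets $P$. Let $C$ be a smooth projective curve of genus $a_1$. For $p\in P$, put $k_p=a_p-a_1+1\ge0$, and choose a connected double cover $C_p\to C$ branched at $2k_p$ points. This is possible also when $k_p=0$, since then $a_1=a_p+1\ge2$. We choose the branch loci pairwise disjoint. By the Riemann--Hurwitz formula, $C_p$ has genus $a_1+a_p$.

The fibre product $\widetilde C$ of the curves $C_p$ over $C$ is smooth, possibly disconnected. The group $G$ acts on it, with $\widetilde C/G=C$ and $\widetilde C/\ker\chi_p=C_p$. Hence $H^*(\widetilde C,\mc O)^G=H^*(C,\mc O)$, while $H^*(\widetilde C,\mc O)_{\chi_p}$ has dimension $a_p$ and lies in degree one. Exactly $|G|\sum k_p$ points of $\widetilde C$ have a non-trivial stabiliser, and each such stabiliser is one of the groups $\langle\gamma_p\rangle$.

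Let $G$ act diagonally on $Y=F\times\widetilde C$. The locus $R\subset Y$ of points with non-trivial stabiliser is the disjoint union of the sets $F^{\gamma_p}\times\{c\}$, where $c$ is fixed by $\gamma_p$. It is smooth, and it has codimension at least two because the action on $F$ is faithful. The stabiliser acts by $-1$ on the normal bundle of $R$. So on $\widetilde Y=\Bl_RY$, every non-trivial stabiliser is generated by a reflection in a component of the exceptional divisor. It follows that
\[
X=\widetilde Y/G
\]
is smooth and projective. Moreover,
\[
H^*(X,\mc O)=H^*(Y,\mc O)^G=H^*(C,\mc O)\oplus\bigoplus_{p\in P}\theta_p\otimes H^1(\widetilde C,\mc O)_{\chi_p}.
\]
Thus $X$ is connected and $h^{p,0}(X)=h^{0,p}(X)=a_p$ for $1\le p\le n$.

Finally, Proposition~\ref{pr:blowup} gives $b(X)\le b(\widetilde Y)\le b(F)\,b(\widetilde C)+n\,b(R)$. The curve $\widetilde C$ has at most $|G|$ components, so the Riemann--Hurwitz formula and the description of $R$ yield
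\[
b(\widetilde C)\le|G|\Bigl(2a_1+2+\sum_{p\in P}k_p\Bigr),\qquad
b(R)\le|G|\sum_{p\in P}k_p\,b(F^{\gamma_p}).
\]
Since $k_p\le a_p+1$ and only finitely many $F$ occur, this proves the bound on $b(X)$.
\end{proof}

\begin{rem}\label{rem:surfaces}
For $n=2$ the hypothesis of Lemma~\ref{lm:outer} is also necessary. Indeed, a surface with $h^{2,0}>0$ is not ruled, so $\chi(\mc O)\ge0$ by Castelnuovo's theorem~\cite[Chapter X]{be-96}. This means $h^{2,0}\ge h^{1,0}-1$. In particular, condition (i) of Theorem~\ref{thm:main} cannot be omitted, and Theorem~\ref{thm:parts}(a) fails for $a_1=3$.
\end{rem}

\section{Applications of the modifications}

\subsection{Outer and off-diagonal Hodge numbers}

\begin{proof}[Proof of Theorem~\ref{thm:parts}(a)]
If $a_1\le2$, every positive integer is at least $a_1-1$. So the hypothesis of Lemma~\ref{lm:outer} holds automatically.
\end{proof}

Away from the diagonal, the effect of blow-ups can be described completely.

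\begin{cor}\label{cor:iff}
Let $X$ be an $n$-dimensional projective manifold and $h$ a formal diamond. The following are equivalent:
\begin{itemize}
\item[(1)] some manifold obtained from $X$ by blow-ups with smooth centres has Hodge numbers $h^{p,q}$ for all $p\ne q$;
\item[(2)] $h$ and $X$ have the same outer numbers, and $l^{p,q}(h)\ge l^{p,q}(X)$ for all $p>q\ge1$.
\end{itemize}
\end{cor}
\begin{proof}
The off-diagonal Hodge numbers and the off-diagonal primitive numbers determine each other. Lemma~\ref{lm:beta} shows that (1) implies (2). Conversely, increase the numbers $l^{m,m}(h)$, $m\ge1$, until Theorem~\ref{thm:blowups} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parts}(b)]
By Corollary~\ref{cor:iff}, it suffices to find $X$ with the given outer numbers and with $l(X)$ diagonal. If all of $h^{1,0},\dots,h^{n,0}$ vanish, take $X=\P^n$. Its blow-ups are rational.

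If $h^{k,0}=g>0$, take $X=Z\times\P^{n-k}$, where $Z$ is given by Proposition~\ref{pr:hyper} with $(a,b)=(k,0)$. Then
\[
(1-w)H(X)\equiv g\,(u^k+v^k)(1-w^{n-k+1}).
\]
The terms containing $w^{n-k+1}$ have degree greater than $n$. So $X$ has the required outer numbers, and $l(X)$ is diagonal.
\end{proof}

\begin{rem}
The sum in Theorem~\ref{thm:blowups} cannot be omitted. For $n=4$ and a surface $Z$ we have $\beta^{3,1}(Z)=h^{2,0}(Z)$ and $\beta^{2,2}(Z)=h^{1,1}(Z)-1$. For points and curves, $\beta^{3,1}=0$. The inequality $h^{1,1}>h^{2,0}$ for surfaces~\cite[\S 1.3]{sc-15} now shows that $\delta^{2,2}\ge\delta^{3,1}$ for every sequence of blow-ups of a fourfold.
\end{rem}

\subsection{Betti numbers and density}

\begin{proof}[Proof of Theorem~\ref{thm:parts}(c)]
Let $h$ be the formal diamond with primitive numbers
\[
l^{1,0}=\tfrac12b_1,\qquad l^{m,m}=b_{2m}-b_{2m-2},\qquad l^{m+1,m}=\tfrac12(b_{2m+1}-b_{2m-1})\qquad(m\ge1),
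\]
and with $l^{p,q}=0$ for $p-q\ge2$. Its row sums are $b_0,\dots,b_{2n}$.

Take $X=C\times\P^{n-1}$, where $C$ is a curve of genus $b_1/2$. Then $X$ has the outer numbers of $h$, and $l(X)=\e_{1,1}$. For $\delta=l(h)-l(X)$, the sum in Theorem~\ref{thm:blowups} is zero, and $\delta^{m,m}\ge M-1\ge M_1$. So $h$ is realised by an iterated blow-up of $X$.
\end{proof}

Some lower bound of this kind is needed: on fourfolds with $b_2=1$, the number $b_3$ is bounded in terms of $b_4$, see~\cite[\S 1.4]{sc-15}. By a \emph{formal Betti vector} we mean the vector of row sums of a formal diamond.

\begin{cor}\label{cor:density}
Fix $n\ge2$ and let $T\to\infty$.
\begin{itemize}
\item[(1)] Among the formal Hodge diamonds with entries at most $T$, the proportion realised by projective manifolds is bounded below by a positive constant.
\item[(2)] Among the formal Betti vectors with entries at most $T$, the proportion realised by projective manifolds is $1-O(1/T)$.
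\end{itemize}
\end{cor}
\begin{proof}
In the coordinates $l^{p,q}$, $(p,q)\neq(0,0)$, formal diamonds are the lattice points of an orthant. Bounding the entries by $T$ cuts out a polytope which, up to a bounded shift of its facets, is the $T$-fold dilate of a fixed one. The inequalities $h^{p,0}\ge h^{1,0}\ge0$, together with (ii) and (iii), define a translate of a convex subcone of the orthant. This subcone has non-empty interior, as one sees by choosing first the outer, then the inner off-diagonal, and then the diagonal coordinates. So (1) follows from Theorem~\ref{thm:main} by counting lattice points.

Similarly, formal Betti vectors are the lattice points of an $n$-dimensional orthant, with coordinates $b_j-b_{j-2}$ for $1\le j\le n$, halved for odd $j$ (here $b_{-1}=0$). Theorem~\ref{thm:parts}(c) misses only points on finitely many hyperplanes. This gives (2).
\end{proof}

\section{Concluding remarks}

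Theorem~\ref{thm:main} controls the middle row and allows all outer numbers to be non-zero, but it does not contain Theorem~\ref{thm:schreieder}. There the bound on the diagonal is independent of the other entries, whereas ours grows linearly with them. For surfaces such growth is unavoidable, since $h^{1,1}>h^{2,0}$. We have not tried to make the constant $M(n)$ small.

{\medskip\noindent\bf Problem.} Describe the closed convex cone spanned by the semigroup $S_n$.

\medskip
Condition (ii) is needed in our proof only because the manifolds of Lemma~\ref{lm:outer} have inner off-diagonal classes which blow-ups cannot remove. By Theorem~\ref{thm:parts}(b), it is unnecessary for the off-diagonal numbers when holomorphic forms occur in just one positive degree.

{\medskip\noindent\bf Problem.} Given $a_2,\dots,a_n\ge0$, is there a projective manifold $X$ with $h^{1,0}=0$, with $h^{p,0}=a_p$ for $p\ge2$, and with $l(X)$ diagonal? By Corollary~\ref{cor:iff}, a positive answer would determine all off-diagonal Hodge numbers of manifolds with $h^{1,0}=0$.

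\medskip
Finally, for $n\ge3$ the condition in Lemma~\ref{lm:outer} is not necessary, as the product of a K3 surface and a curve of large genus shows.

{\medskip\noindent\bf Problem.} Determine the outer Hodge numbers of projective manifolds with $h^{1,0}\ge3$ in dimensions $n\ge3$.

\end{document}
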